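\documentclass{article}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[noadjust,nocompress]{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}

\newcommand{\F}{\mathbb F}
\newcommand{\Tr}{\operatorname{Tr}}

\title{The exponent of $R(C_{2k+1},K_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that $R(C_{2k+1},K_n)=n^{1+1/k+o(1)}$ for every fixed $k$.
Thus the exponent in an upper bound of Erd\H{o}s is correct for all odd cycles, as predicted by Conlon, Mattheus, Mubayi and Verstra\"ete.
This was previously known only for the triangle.
\end{abstract}

\section{Introduction}

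Comparing a cycle with a clique is one of the oldest problems of graph Ramsey theory.
Given graphs $G$ and $H$, the {\it Ramsey number} $R(G,H)$ is the least $N$ such that, however the edges of $K_N$ are coloured red and blue, a red copy of $G$ or a blue copy of $H$ appears.
In particular, $R(G,K_n)>N$ exactly when some $N$-vertex graph has neither a copy of $G$ nor an independent set of size $n$.

Cambie and Freschi~\cite{CF26} recently showed that $R(C_\ell,H)\le(\ell-1)e(H)+1$ for every cycle $C_\ell$ and every graph $H$ without isolated vertices.
For fixed $\ell$ and $H=K_n$, this is quadratic in $n$.
The best known bound for a fixed odd cycle against a clique is the following.
Its exponent goes back to Erd\H{o}s~\cite{Erdos59} (see also~\cite{EFRS78}), and the case $k=1$ is due to Ajtai, Koml\'os and Szemer\'edi~\cite{AKS80}.

\begin{theorem}[Sudakov~\cite{Sudakov02}, and Li and Zang~\cite{LZ03}]\label{thm:upper}
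For every fixed $k\ge1$, we have
$$R(C_{2k+1},K_n)=O\left(\frac{n^{1+1/k}}{(\log n)^{1/k}}\right).$$
\end{theorem}

Kim~\cite{Kim95} proved a matching lower bound for $k=1$.

\smallskip

For every $k\ge2$, a polynomial gap has remained.
Spencer~\cite{Spencer77} obtained the lower bound $n^{1+1/(2k-1)-o(1)}$ in 1977, and Bohman and Keevash~\cite{BK10} improved its logarithmic factor.
Mubayi and Verstra\"ete~\cite{MuV24} found larger exponents for $C_5$ and $C_7$, which Conlon, Mattheus, Mubayi and Verstra\"ete~\cite{CMMV24} raised to $10/7$ and $5/4$.
For $k\ge4$, Campos, Jenssen, Michelen, Pfender and Sahasrabudhe~\cite{CJMPS25} reached the exponent $1+2/(4k-3)$.
The last two papers both suggest that the answer to the following question is positive.

\begin{ques}[see~\cite{CMMV24,CJMPS25}]\label{question}
Is $R(C_{2k+1},K_n)=n^{1+1/k+o(1)}$ for every fixed $k\ge2$?
\end{ques}

In~\cite{CMMV24} this exponent is obtained conditionally, from a conjecture on dense bipartite graphs of large girth.
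We answer Question~\ref{question} unconditionally, by constructing graphs that avoid all short odd cycles at once.

\begin{theorem}\label{thm:main}
For every $k\ge1$ there is $C>0$ such that, for every $N\ge2$, some $N$-vertex graph $G$ has no odd cycle of length at most $2k+1$ and satisfies
$$\alpha(G)\le N^{k/(k+1)}\exp\left(C(\log N)^{4/5}\right).$$
\end{theorem}

If $n$ is large and $N=\lfloor n^{1+1/k}\exp(-5C(\log n)^{4/5})\rfloor$, this graph has $\alpha(G)<n$.
Together with Theorem~\ref{thm:upper}, this gives the following.

\begin{corollary}\label{cor:main}
For every fixed $k\ge1$, we have $R(C_{2k+1},K_n)=n^{1+1/k+o(1)}$ as $n\to\infty$.
\end{corollary}

For instance, $R(C_5,K_n)=n^{3/2+o(1)}$ and $R(C_7,K_n)=n^{4/3+o(1)}$.

\smallskip

It matters here that the cycle is fixed.
For long cycles, Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS78} conjectured the exact value $R(C_\ell,K_n)=(\ell-1)(n-1)+1$ whenever $\ell\ge n\ge3$ and $(\ell,n)\neq(3,3)$.
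Keevash, Long and Skokan~\cite{KLS21} proved this for large $n$, and a proof of the full conjecture is given in the preprint~\cite{OpenAI26}.

\smallskip

As in~\cite{MuV24,MaV24,CMMV24}, our graph is a union of small graphs placed on the blocks of a geometry.
The vertex set is $X^{k+1}$, where $X$ is a vector space over a finite field, and the blocks in {\it direction} $c$ are the cosets of $\{(x,cx,\dots,c^kx):x\in X\}$.
This geometry has many short cycles.
We control them by requiring adjacent vertices to agree on a few quadratic forms, an idea that goes back to Behrend~\cite{Behrend46} and to Ruzsa and Szemer\'edi~\cite{RS78}.
A rank argument then shows that, in a closed walk of length at most $2k+1$, the steps in each direction sum to zero separately.
It is therefore enough to use, in each direction, one Cayley graph without short odd cycles.

Since parallel blocks must carry the same Cayley graph, we cannot make independent random choices on the blocks, as the earlier constructions do.
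We bound the independence number by the polynomial method instead.
A condenser of Guruswami, Umans and Vadhan~\cite{GUV09} supplies a short list of Cayley graphs, one of which has an edge inside any given large subset of a block.
A Kakeya-type inequality then shows that an independent set gains little from the fact that each direction uses only one graph of the list.
Tools from randomness extraction were first used to beat eigenvalue bounds by Wigderson and Zuckerman~\cite{WZ99}.

Section~\ref{sec:mainproof} contains the proof of Theorem~\ref{thm:main}.
Further consequences and open problems are collected in Section~\ref{sec:end}.

\subsection{Notation}

For a graph $G$, the number of edges, the independence number and the chromatic number are $e(G)$, $\alpha(G)$ and $\chi(G)$.
The field with $q$ elements is $\F_q$.
If $q$ is a power of the prime $p$, then $\Tr\colon\F_q\to\F_p$ is the trace; we only need that it takes each value exactly $q/p$ times.
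For subsets $A,B$ of an abelian group, $A\pm B:=\{x\pm y:x\in A,\,y\in B\}$.
A {\it fibre} of a map is the preimage of a single point.
Logarithms are natural, $0^0=1$, and $[n]:=\{1,\dots,n\}$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

The proof rests on a few lemmas, of which the first controls short closed walks.
We index the coordinates of $v\in X^{k+1}$ as $v=(v_0,\dots,v_k)$.

\begin{lem}\label{lem:walk}
Let $q$ be odd, and let $\langle\cdot,\cdot\rangle$ be a symmetric bilinear form on a vector space $X$ over $\F_q$.
Let $\ell\le2k+1$ and $v^{(1)},\dots,v^{(\ell+1)}\in X^{k+1}$, with $v^{(\ell+1)}=v^{(1)}$.
Suppose that
\begin{itemize}
\item for each $0\le j\le k$, the value $\langle v^{(i)}_0,v^{(i)}_j\rangle$ does not depend on $i$;
\item for each $i\in[\ell]$, we have $v^{(i+1)}-v^{(i)}=(x_i,c_ix_i,\dots,c_i^kx_i)$, where $c_i\in\F_q$, $x_i\in X$ and $\langle x_i,x_i\rangle\ne0$.
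\end{itemize}
Then $\sum_{i:\,c_i=c}x_i=0$ for every $c\in\F_q$.
\end{lem}

\begin{proof}
Put $\gamma_i:=(1,c_i,\dots,c_i^k)\in\F_q^{k+1}$.
Let $\rho$ be the dimension of the span of $\gamma_1,\dots,\gamma_\ell$, and let $E\subseteq X$ be the span of $x_1,\dots,x_\ell$.
We bound $\rho$ in two ways.

Comparing $v^{(i)}$ and $v^{(i+1)}$ in the first assumption gives
$$c_i^j\langle v^{(i)}_0,x_i\rangle+\langle v^{(i)}_j,x_i\rangle+c_i^j\langle x_i,x_i\rangle=0\qquad(0\le j\le k).$$
The case $j=0$ says that $\langle v^{(i)}_0,x_i\rangle=-\frac12\langle x_i,x_i\rangle$.
Substituting this back, we get $\langle v^{(i)}_j,x_i\rangle=-\frac12\langle x_i,x_i\rangle c_i^j$ for all $j$.
Define a linear map $\phi\colon X\to\F_q^{k+1}$ by $\phi(x):=(\langle v^{(1)}_0,x\rangle,\dots,\langle v^{(1)}_k,x\rangle)$.
As $v^{(i)}_j=v^{(1)}_j+\sum_{t<i}c_t^jx_t$, we have
$$-\tfrac12\langle x_i,x_i\rangle\,\gamma_i=\phi(x_i)+\sum_{t<i}\langle x_t,x_i\rangle\,\gamma_t.$$
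The coefficient on the left is non-zero, so induction on $i$ shows that every $\gamma_i$ lies in $\phi(E)$.
Hence $\rho\le\dim E$.

On the other hand, the walk is closed, and so
\begin{equation}\label{eq:closed}
\sum_{i=1}^\ell c_i^jx_i=0\qquad(0\le j\le k).
\end{equation}
Thus the vectors $(c_1^j,\dots,c_\ell^j)$ with $0\le j\le k$ lie in the kernel of the surjection $\F_q^\ell\to E$ given by $y\mapsto\sum_iy_ix_i$.
They span a space of dimension $\rho$, because row rank equals column rank.
Hence $\rho\le\ell-\dim E$.

Adding the two bounds gives $2\rho\le2k+1$, that is, $\rho\le k$.
By the Vandermonde determinant, the $c_i$ therefore take at most $k$ distinct values.
Given $c$, we can then find a polynomial $f$ of degree at most $k$ with $f(c)=1$ and with $f(c_i)=0$ whenever $c_i\ne c$.
By~\eqref{eq:closed} we have $\sum_if(c_i)x_i=0$, which is the conclusion.
\end{proof}

The next lemma compares parallel slices of a union of lines.
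It is a form of Dvir's argument for the finite field Kakeya problem~\cite{Dvir09}; related statements appear in the work of Nie and Wang~\cite{NW15} and of Green and Ruzsa~\cite{GR19}.

\begin{lem}\label{lem:kakeya}
Let $L\subseteq\F_q^M\times\F_q^M$, and put $Y_c:=\{y-cz:(y,z)\in L\}$ for $c\in\F_q$.
For every non-empty $D\subseteq\F_q$ and every $c^*\in\F_q$, we have
$$|Y_{c^*}|\le\left(\frac{Mq}{|D|}\right)^M\sum_{c\in D}|Y_c|.$$
\end{lem}

\begin{proof}
Let $d:=\lceil|D|/M\rceil\le q$.
By averaging, there is a grid $B=B_1\times\dots\times B_M$, with $B_i\subseteq\F_q$ and $|B_i|=d$, such that $|B\cap Y_{c^*}|\ge(d/q)^M|Y_{c^*}|$.
It suffices to prove that $|B\cap Y_{c^*}|\le\sum_{c\in D}|Y_c|$.
Suppose otherwise.

Every function $B\to\F_q$ is given by a unique polynomial of degree less than $d$ in each variable.
Among these polynomials, those vanishing on $B\setminus Y_{c^*}$ form a space of dimension $|B\cap Y_{c^*}|$.
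By our assumption, this space contains some $P\ne0$ that also vanishes on $\bigcup_{c\in D}Y_c$.
For $(y,z)\in L$, the polynomial $P(y-tz)$ in the variable $t$ has degree at most $M(d-1)<|D|$ and vanishes on $D$, so it vanishes at $t=c^*$.
Thus $P$ vanishes on $Y_{c^*}$, and hence on all of $B$.
This contradicts $P\neq0$.
\end{proof}

We also need a small family of linear maps that cannot all shrink the same large set.
The following is a version of the Reed--Solomon condenser of Guruswami, Umans and Vadhan~\cite{GUV09}.
Their argument is short, and we reproduce it in Appendix~\ref{app:condenser}.

\begin{lem}\label{lem:condenser}
Let $p$ be a prime and let $h,s$ be positive integers with $h<p$.
There are $\F_p$-linear maps $\xi_\sigma\colon\F_p^h\to\F_p^s$, one for each $\sigma\in\F_p$, such that every $A\subseteq\F_p^h$ with $|A|\ge p^s$ satisfies
$$\sum_{\sigma\in\F_p}|\xi_\sigma(A)|\ge\left(\frac{p}{hs}\right)^s.$$
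\end{lem}

The remaining two ingredients are derived from a standard Fourier estimate.
For a subset $S$ and a character $\psi$ of a finite abelian group, write $\widehat S(\psi):=\sum_{x\in S}\psi(x)$.

\begin{proposition}\label{prop:fourier}
Let $S$ be a non-empty subset of a finite abelian group $\Gamma$, with $|\widehat S(\psi)|\le\mu|S|$ for every non-trivial character $\psi$.
If $A,B\subseteq\Gamma$ and $(A+B)\cap S=\emptyset$, then $\sqrt{|A||B|}\le\mu|\Gamma|$.
\end{proposition}

\begin{proof}
By orthogonality, $\sum_\psi\widehat A(\psi)\widehat B(\psi)\overline{\widehat S(\psi)}=0$.
The trivial character contributes $|A||B||S|$.
By the Cauchy--Schwarz inequality and Parseval's identity, the other terms sum to at most $\mu|S||\Gamma|\sqrt{|A||B|}$ in absolute value.
\end{proof}

The first application is a Cayley graph with no short odd cycle and polynomially small independence ratio.
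It is an odd characteristic variant of the graphs obtained from BCH codes by Alon~\cite{Alon94} and by Alon and Kahale~\cite{AK98}.

\begin{lem}\label{lem:theta}
Let $Q$ be a power of a prime $p>2k+1$, and let
$$\Theta:=\{(t,t^3,\dots,t^{2k+1}):t\in\F_Q\setminus\{0\}\}\subseteq\F_Q^{k+1}.$$
Then $\Theta=-\Theta$, and the following hold.
\begin{enumerate}
\item[(a)] If $\ell\le2k+1$ is odd, then no $\ell$ elements of $\Theta$, with repetitions allowed, sum to zero.
\item[(b)] If $Z\subseteq\F_Q^{k+1}$ and $(Z-Z)\cap\Theta=\emptyset$, then $|Z|\le4kQ^{-1/2}\cdot Q^{k+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
All exponents are odd, so $\Theta=-\Theta$.
For (a), suppose that the elements with parameters $t_1,\dots,t_\ell$ sum to zero.
Let $P_j$ and $e_j$ be the power sums and the elementary symmetric functions of $t_1,\dots,t_\ell$.
Then $P_j=0$ for odd $j\le\ell$.
Newton's identities state that $ie_i=\sum_{j=1}^i(-1)^{j-1}e_{i-j}P_j$ for $i\le\ell$.
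If $i$ is odd, then in each term either $j$ or $i-j$ is odd.
Since $p>\ell$, induction gives $e_i=0$ for all odd $i\le\ell$.
But $e_\ell=t_1\cdots t_\ell\ne0$, a contradiction.

For (b), we use Weil's bound~\cite[Thm.~5.38]{LN97}: if $\psi_0$ is a non-trivial additive character of $\F_Q$ and $f\in\F_Q[t]$ has degree $d\ge1$ coprime to $p$, then $|\sum_{t\in\F_Q}\psi_0(f(t))|\le(d-1)\sqrt Q$.
Every non-trivial character $\psi$ of $\F_Q^{k+1}$ is the composition of $\psi_0$ with a non-zero linear form.
Hence $|\widehat\Theta(\psi)|\le2k\sqrt Q+1\le4kQ^{-1/2}|\Theta|$.
Now apply Proposition~\ref{prop:fourier} with $A=Z$ and $B=-Z$.
\end{proof}

The second application will let us meet the condition $\langle x_i,x_i\rangle\ne0$ of Lemma~\ref{lem:walk}.
A single quadratic form vanishes on a subspace of about half the dimension, which is too large for our purposes, so we use several forms together.

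\begin{lem}\label{lem:beta}
Let $q$ be odd, let $w$ be an odd prime, and let $X=\F_q^{w^3}$.
There is a symmetric bilinear map $\beta\colon X\times X\to\F_q^{8w^2}$ such that, whenever $A,B\subseteq X$ and $|A|,|B|>q^{w^2}$, some $x\in A$ and $y\in B$ satisfy $\beta(x-y,x-y)\ne0$.
\end{lem}

\begin{proof}
Identify $X$ with the space of polynomials over $\F_q$ in three variables that have degree less than $w$ in each variable.
Let $S:=\{(i,j,i^2+j^2):i,j\in\F_w\}\subseteq\F_w^3$.
Let $J$ consist of the $8w^2$ elements of $\{0,\dots,2w-1\}^3$ whose reduction modulo $w$ lies in $S$.
We define $\beta(x,y)$ as the list of coefficients of the product $xy$ at the monomials with exponent in $J$.

Suppose that $\beta(x-y,x-y)=0$ for all $x\in A$ and $y\in B$.
For $x,x'\in A$ and $y,y'\in B$, we then have
$$2\beta(x-x',y-y')=\beta(x-y',x-y')+\beta(x'-y,x'-y)-\beta(x-y,x-y)-\beta(x'-y',x'-y')=0.$$
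So $\beta$ vanishes on $U\times U'$, where $U$ and $U'$ are the spans of $A-A$ and $B-B$.
Both have dimension greater than $w^2$.
Order the monomials lexicographically, and let $\Lambda,\Lambda'\subseteq\{0,\dots,w-1\}^3$ be the sets of leading exponents of the non-zero elements of $U$ and $U'$.
By Gaussian elimination, $|\Lambda|=\dim U>w^2$ and $|\Lambda'|=\dim U'>w^2$.

For a non-trivial character $\psi$ of $\F_w^3$, the sum $\widehat S(\psi)$ is either zero or a product of two quadratic Gauss sums, so $|\widehat S(\psi)|\le w=|S|/w$.
By Proposition~\ref{prop:fourier}, applied to the reductions of $\Lambda$ and $\Lambda'$ modulo $w$, the set $\Lambda+\Lambda'$ meets $J$.
Leading exponents add under multiplication, so there are $u\in U$ and $u'\in U'$ such that the leading exponent of $uu'$ lies in $J$.
Then $\beta(u,u')\ne0$, a contradiction.
\end{proof}

We can now construct the graph.

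\begin{proof}[Proof of Theorem~\ref{thm:main}]
By increasing $C$, we may assume that $N$ is large in terms of $k$.
All implicit constants depend only on $k$.
Put $\lambda:=\log N$, and use Bertrand's postulate to choose primes $w$ and $p$ with
$$\lambda^{1/5}\le w\le2\lambda^{1/5}\qquad\text{and}\qquad\lambda^{8(k+1)}\le p\le2\lambda^{8(k+1)}.$$
Let $m:=w^3$, let $a$ be the least positive integer with $p^{am(k+1)}\ge N$, and set
$$q:=p^a,\qquad h:=am,\qquad b:=4(2km+a+1),\qquad Q:=p^b,\qquad s:=(k+1)b.$$
The choice of $a$ gives
\begin{equation}\label{eq:order}
N\le q^{m(k+1)}<Np^{m(k+1)}.
\end{equation}
It follows that $a\le\log q\le\lambda^{2/5}$ and $h\le\lambda$, and that $m,s=O(\lambda^{3/5})$.
In particular, $hs\le\lambda^2\le p^{1/(4(k+1))}$ and $km\le p$.
Therefore
\begin{equation}\label{eq:parameters}
(hs)^s\le Q^{1/4}\qquad\text{and}\qquad q\,(kmp)^{km}\le p^{a+2km}=Q^{1/4}/p.
\end{equation}

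Let $X:=\F_q^m$, and let $\beta$ be given by Lemma~\ref{lem:beta}.
Fix $\F_p$-linear identifications of $X$ with $\F_p^h$ and of $\F_Q^{k+1}$ with $\F_p^s$.
Then Lemma~\ref{lem:condenser} gives $\F_p$-linear maps $\xi_\sigma\colon X\to\F_p^s$, and Lemma~\ref{lem:theta} gives a set $\Theta\subseteq\F_p^s$.
Define the {\it type} of $v\in X^{k+1}$ to be
$$\bigl(\beta(v_0,v_0),\beta(v_0,v_1),\dots,\beta(v_0,v_k)\bigr).$$
There are at most $q^{8(k+1)w^2}$ types.
Let $G$ be the graph on $X^{k+1}$ in which $u$ and $v$ are adjacent if they have the same type and there are $c\in\F_q$ and $x\in X$ with
\begin{equation}\label{eq:edge}
u-v=(x,cx,\dots,c^kx),\qquad\beta(x,x)\ne0,\qquad\xi_{\Tr(c)}(x)\in\Theta.
\end{equation}
This relation is symmetric because $\Theta=-\Theta$, and it has no loops because $\beta(0,0)=0$.

\begin{claim}\label{claim:cycles}
The graph $G$ has no odd cycle of length at most $2k+1$.
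\end{claim}

\begin{proof}
Suppose that $v^{(1)},\dots,v^{(\ell)},v^{(\ell+1)}=v^{(1)}$ is such a cycle.
All its vertices have the same type.
Let $c_i$ and $x_i$ satisfy~\eqref{eq:edge} for the difference $v^{(i+1)}-v^{(i)}$.
A uniformly random linear form on $\F_q^{8w^2}$ vanishes at the non-zero vector $\beta(x_i,x_i)$ with probability $1/q$.
As $q>\ell$, some linear form $\eta$ vanishes at none of these vectors.
Hence Lemma~\ref{lem:walk} applies with $\langle x,y\rangle:=\eta(\beta(x,y))$.

Since $\ell$ is odd, some value $c$ occurs an odd number of times among $c_1,\dots,c_\ell$.
By Lemma~\ref{lem:walk} we have $\sum_{i:\,c_i=c}x_i=0$, and so $\sum_{i:\,c_i=c}\xi_{\Tr(c)}(x_i)=0$.
Every term of the last sum lies in $\Theta$, contrary to Lemma~\ref{lem:theta}(a).
\end{proof}

Put $T:=p^sq^{w^2}$.

\begin{claim}\label{claim:independent}
If $I$ is an independent set of $G$ whose vertices all have the same type, then $|I|\le p^{s+1}q^{km+1}T$.
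\end{claim}

\begin{proof}
For $c\in\F_q$, $\sigma\in\F_p$ and $v\in X^{k+1}$, let
$$\pi_c(v):=(v_1,\dots,v_k)-c\,(v_0,\dots,v_{k-1})\in\F_q^{km}\qquad\text{and}\qquad\Phi_{c,\sigma}(v):=(\pi_c(v),\xi_\sigma(v_0)).$$
Note that $\pi_c(u)=\pi_c(v)$ if and only if $u-v=(x,cx,\dots,c^kx)$ with $x=u_0-v_0$.
In particular, $v$ is determined by $\pi_c(v)$ and $v_0$.

Suppose that $|I|>p^{s+1}q^{km+1}T$.
As long as a fibre of some $\Phi_{c,\sigma}$ contains at least one but fewer than $T$ vertices of $I$, delete these vertices from $I$.
The $pq$ maps $\Phi_{c,\sigma}$ have at most $p^{s+1}q^{km+1}$ fibres altogether, and each fibre is used at most once.
So the process ends with a non-empty set, which we still call $I$.

For $c\in\F_q$ and $y\in\pi_c(I)$, let $A_{c,y}:=\{v_0:v\in I,\ \pi_c(v)=y\}\subseteq X$.
After the deletions,
\begin{equation}\label{eq:fibres}
\text{for all $c$, $y$ and $\sigma$, every element of $\xi_\sigma(A_{c,y})$ has at least $T$ preimages in $A_{c,y}$.}
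\end{equation}
We derive three inequalities for the numbers
$$\nu(c):=|\pi_c(I)|\qquad\text{and}\qquad\nu(c,\sigma):=|\Phi_{c,\sigma}(I)|=\sum_{y\in\pi_c(I)}|\xi_\sigma(A_{c,y})|.$$

First, by~\eqref{eq:fibres} each $A_{c,y}$ has at least $T\ge p^s$ elements.
Applying Lemma~\ref{lem:condenser} to these sets, summing over $y$ and using~\eqref{eq:parameters}, we get
\begin{equation}\label{eq:large}
\sum_{\sigma\in\F_p}\nu(c,\sigma)\ge Q^{-1/4}p^s\,\nu(c)\qquad\text{for every }c\in\F_q.
\end{equation}

Second, fix $c$ and $y\in\pi_c(I)$, and let $Z:=\xi_{\Tr(c)}(A_{c,y})$.
Suppose that $z,z'\in Z$ and $z-z'\in\Theta$.
By~\eqref{eq:fibres}, each of $z$ and $z'$ has at least $T>q^{w^2}$ preimages in $A_{c,y}$.
Lemma~\ref{lem:beta}, applied to these two sets of preimages, gives $u,v\in I$ with $\pi_c(u)=\pi_c(v)=y$ such that $x:=u_0-v_0$ satisfies $\beta(x,x)\ne0$ and $\xi_{\Tr(c)}(x)=z-z'$.
Then $u$ and $v$ have the same type and satisfy~\eqref{eq:edge}, although $I$ is independent.
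So $(Z-Z)\cap\Theta=\emptyset$, and Lemma~\ref{lem:theta}(b) gives $|Z|\le4kQ^{-1/2}p^s$.
Summing over $y$, we get
\begin{equation}\label{eq:small}
\nu(c,\Tr(c))\le4kQ^{-1/2}p^s\,\nu(c)\qquad\text{for every }c\in\F_q.
\end{equation}

Third, fix $\sigma\in\F_p$, and partition $I$ into the sets $I_z:=\{v\in I:\xi_\sigma(v_0)=z\}$ with $z\in\F_p^s$.
This partition does not depend on $c$, and $\nu(c,\sigma)=\sum_z|\pi_c(I_z)|$ for every $c$.
For each $z$, apply Lemma~\ref{lem:kakeya} with $M=km$, with $D=\Tr^{-1}(\sigma)$, and with $L$ the set of pairs $((v_1,\dots,v_k),(v_0,\dots,v_{k-1}))$ for $v\in I_z$.
Here $Y_c=\pi_c(I_z)$ and $|D|=q/p$.
Summing over $z$, we get
\begin{equation}\label{eq:transfer}
\nu(c^*,\sigma)\le(kmp)^{km}\sum_{c:\,\Tr(c)=\sigma}\nu(c,\sigma)\qquad\text{for every }c^*\in\F_q.
\end{equation}

Now choose $c^*$ so that $\nu(c^*)$ is as large as possible.
Using~\eqref{eq:large}, \eqref{eq:transfer} and~\eqref{eq:small} in turn, we obtain
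$$Q^{-1/4}p^s\,\nu(c^*)\le\sum_{\sigma\in\F_p}\nu(c^*,\sigma)\le(kmp)^{km}\sum_{c\in\F_q}\nu(c,\Tr(c))\le q\,(kmp)^{km}\cdot4kQ^{-1/2}p^s\,\nu(c^*).$$
By~\eqref{eq:parameters}, the right-hand side is at most $(4k/p)\,Q^{-1/4}p^s\,\nu(c^*)$.
This is impossible, since $\nu(c^*)>0$ and $p>4k$.
\end{proof}

Splitting an arbitrary independent set by type and applying Claim~\ref{claim:independent}, we find
$$\alpha(G)\le q^{8(k+1)w^2}\cdot p^{s+1}q^{km+1}T=q^{km}\cdot p^{2s+1}\cdot q^{(8k+9)w^2+1}.$$
By~\eqref{eq:order} we have $q^{km}\le N^{k/(k+1)}p^{km}$.
Hence
$$\log\frac{\alpha(G)}{N^{k/(k+1)}}\le O\left((m+s)\log p+w^2\log q\right)=O\left(\lambda^{3/5}\log\lambda+\lambda^{4/5}\right)=O\left(\lambda^{4/5}\right).$$
Also by~\eqref{eq:order}, the graph $G$ has at least $N$ vertices.
In view of Claim~\ref{claim:cycles}, any induced subgraph of $G$ on $N$ vertices has the required properties.
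\end{proof}

\section{Concluding remarks}\label{sec:end}

The bounds in Theorems~\ref{thm:upper} and~\ref{thm:main} determine $R(C_{2k+1},K_n)$ up to a factor $\exp(O((\log n)^{4/5}))$.
We have not optimised this factor, and it would be interesting to know whether it can be replaced by a power of $\log n$ when $k\ge2$.
Our argument bypasses the conjecture of~\cite{CMMV24} on bipartite graphs of large girth and does not prove it.
It also says nothing about even cycles, since Lemma~\ref{lem:walk} allows closed walks whose steps cancel in pairs.
In particular, it leaves open the problem of Erd\H{o}s, recalled in~\cite{CF26}, of whether $R(C_4,K_n)\le n^{2-\epsilon}$ for some $\epsilon>0$ and all large $n$.

\smallskip

Theorem~\ref{thm:main} also shows that the largest chromatic number of an $N$-vertex graph with no odd cycle of length at most $2k+1$ is $N^{1/(k+1)+o(1)}$.
The lower bound follows from $\chi(G)\ge N/\alpha(G)$.
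The upper bound is well known, and follows by repeatedly removing the independent sets provided by Theorem~\ref{thm:upper} (see also~\cite{Denley94}).

\smallskip

Finally, our graphs can be superimposed at random, in the manner of Alon and R\"odl~\cite{AR05}.
This determines the exponent of the Ramsey number of any fixed list of odd cycles against a clique.
The details are in Appendix~\ref{app:multicolour}.

\appendix

\section{Proof of Lemma~\ref{lem:condenser}}\label{app:condenser}

\begin{proof}
Identify $\F_p^h$ with the space of polynomials $f\in\F_p[t]$ of degree less than $h$.
Let $\omega$ generate the multiplicative group of $\F_p$, and define
$$\xi_\sigma(f):=\bigl(f(\sigma),f(\omega\sigma),\dots,f(\omega^{s-1}\sigma)\bigr).$$
Let $d:=\lceil p/(hs)\rceil\le p$, and suppose that $\sum_\sigma|\xi_\sigma(A)|<d^s$.
We show that $|A|<p^s$.

By counting coefficients, there is a non-zero $s$-variable polynomial $P$ over $\F_p$, of degree less than $d$ in each variable, that vanishes on $\bigcup_\sigma\xi_\sigma(A)$.
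For $f\in A$, the polynomial
\begin{equation}\label{eq:composite}
P\bigl(f(t),f(\omega t),\dots,f(\omega^{s-1}t)\bigr)
\end{equation}
has degree at most $s(d-1)(h-1)<p$ and vanishes on $\F_p$.
So it is the zero polynomial.

Choose $\theta$ in the algebraic closure of $\F_p$ with $\theta^{p-1}=\omega$.
Then $\theta^{p^i}=\omega^i\theta$ for all $i\ge0$.
Thus $\theta$ has $p-1\ge h$ distinct conjugates over $\F_p$, and so the values $f(\theta)$ with $f\in A$ are distinct.
Moreover, $f(\omega^i\theta)=f(\theta)^{p^i}$.
Putting $t=\theta$ in~\eqref{eq:composite}, we see that each of these values is a root of
$$P^*(y):=P\bigl(y,y^p,\dots,y^{p^{s-1}}\bigr).$$
As $d\le p$, distinct monomials of $P$ give distinct powers of $y$, all with exponent less than $p^s$.
Hence $P^*$ is non-zero, and $|A|\le\deg P^*<p^s$.
\end{proof}

\section{An observation on several colours}\label{app:multicolour}

Here $R(H_1,\dots,H_{r+1})$ is the least $N$ such that every colouring of the edges of $K_N$ with colours $1,\dots,r+1$ has, for some $i$, a copy of $H_i$ in colour $i$.
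When all the cycles are triangles, the following is due to Alon and R\"odl~\cite{AR05}, whose method we use for the lower bound.

\begin{proposition}\label{prop:multicolour}
For fixed positive integers $k_1,\dots,k_r$, we have
$$R(C_{2k_1+1},\dots,C_{2k_r+1},K_n)=n^{\kappa+o(1)},\qquad\text{where }\kappa:=1+\frac1{k_1}+\dots+\frac1{k_r}.$$
\end{proposition}

\begin{proof}
For the lower bound, let $n$ be large and put $t:=\lfloor n/(3r\log n)\rfloor$.
For each $i\in[r]$, Theorem~\ref{thm:main} gives a graph $G_i$ on $N_i=t^{1+1/k_i-o(1)}\le t^2$ vertices with $\alpha(G_i)<t$ and no odd cycle of length at most $2k_i+1$.
Let $N:=\lfloor t\prod_i(N_i/t)\rfloor=n^{\kappa-o(1)}$, and choose maps $f_i\colon[N]\to V(G_i)$ independently and uniformly at random.
Give the pair $uv$ the least colour $i$ for which $f_i(u)f_i(v)$ is an edge of $G_i$, and colour $r+1$ if there is no such $i$.

A copy of $C_{2k_i+1}$ in colour $i$ would give a closed walk of length $2k_i+1$ in $G_i$, and hence an odd cycle of at most that length.
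So there is no such copy.
A clique in colour $r+1$ is mapped by each $f_i$ to an independent set, so it lies in $\bigcap_if_i^{-1}(A_i)$ for some sets $A_i\subseteq V(G_i)$ of size $t$.
There are at most $t^{2rt}\le e^{2n/3}$ choices for these sets.
For each choice, the intersection has at least $n$ elements with probability at most
$$\binom Nn\prod_{i=1}^r\left(\frac t{N_i}\right)^n\le\left(\frac{et}n\right)^n\le e^{-n}.$$
Thus, with positive probability, there is no $K_n$ in colour $r+1$.

For the upper bound, we show by induction on $r$ that a colouring of $K_N$ with none of the listed graphs has $N=O(n^\kappa)$.
This is clear for $r=0$, and we may assume that $N\ge4n$.
The graph formed by the first $r$ colours has no independent set of size $n$.
By the greedy algorithm, at least $N/2$ of its vertices have degree at least $N/(4n)$.
So, for some $i\in[r]$, at least $N/(2r)$ vertices have degree at least $N/(4rn)$ in the graph $F$ formed by colour $i$.

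Li and Zang~\cite{LZ03} proved that, for $k\ge2$, every $C_{2k+1}$-free graph with vertex degrees $d(v)$ has an independent set of size at least $c_k\bigl(\sum_vd(v)^{1/(k-1)}\bigr)^{(k-1)/k}$, where $c_k>0$ depends only on $k$.
If $k_i\ge2$, this gives $\alpha(F)=\Omega(Nn^{-1/k_i})$.
If $k_i=1$, the same bound holds because neighbourhoods in $F$ are independent.
An independent set of $F$ spans no edge of colour $i$, so $\alpha(F)=O(n^{\kappa-1/k_i})$ by induction.
Hence $N=O(n^\kappa)$.
\end{proof}

\end{document}
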